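\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}\newcommand{\cC}{\mathcal C}
\newcommand{\im}{\mathrm i}\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\meas}{meas}\DeclareMathOperator{\dist}{dist}
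\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ad}{ad}

\title{Reducibility of the Quantum Harmonic Oscillator in $d$ Dimensions with Pseudodifferential Time Dependent Perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the harmonic oscillator on $\R^d$, with any fixed frequencies, is reducible under a small time quasiperiodic perturbation given by a quadratic form in $(x,-\im\nabla)$ plus an arbitrary pseudodifferential operator of Shubin order less than two. The excluded forcing frequencies have measure $O(\eps^\beta)$ for any $\beta<1$, and no exponent larger than $1$ is possible.
\end{abstract}

\section{Introduction and statement}

We study the Schr\"odinger equation on $\R^d$
\begin{equation}\label{schro}
\im\dot\psi=H_\eps(\om t)\psi,\qquad H_\eps(\theta):=H_0+\eps W^w(\theta),\qquad H_0:=-\Delta+\sum_{j=1}^d\nu_j^2x_j^2 .
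\end{equation}
The numbers $0<\nu_1\le\dots\le\nu_d$ are fixed and arbitrary. The only parameter is $\om\in\cD:=(0,2\pi)^n$. By $W^w(\theta)$ we denote the Weyl quantization of a real symbol $W(\theta,z)$, where $\theta\in\T^n$ and $z=(x,\xi)\in\R^{2d}$. Let $S^m$ be the Shubin class of symbols with $|\partial_z^\alpha f(z)|\le C_\alpha(1+|z|)^{m-|\alpha|}$ for all $\alpha$. We assume that
\begin{equation}\label{W}
W=Q+V,\qquad V\in C^\infty(\T^n;S^\rho)\ \text{ for some }\rho<2,
\end{equation}
where $V$ is real and $Q(\theta,\cdot)$ is a real quadratic form with $C^\infty$ coefficients.

The eigenvalues of $H_0$ are $\sum_j(2a_j+1)\nu_j$, $a\in\N^d$. Their differences are dense in $\R$ as soon as two of the $\nu_j$ are incommensurable. Two results of Bambusi, Gr\'ebert, Maspero and Robert are the closest to ours.
\begin{itemize}
\item In \cite{BGMR1} they proved that \eqref{schro} is reducible, for $\om$ outside a set of measure $O(\eps^{1/9})$, if $W$ is a \emph{polynomial} of degree at most two with analytic coefficients. They left open the case of more general symbols.
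\item In \cite{BGMR2} they treated general symbols $V$, not necessarily small, with $Q=0$ and a joint Diophantine condition on $\om$ and $\nu$. The conclusion there is that Sobolev norms grow more slowly than any power of $t$.
\end{itemize}
Here we prove reducibility, and hence boundedness of all Sobolev norms, for the whole class \eqref{W}. We make no arithmetic assumption on $\nu$ and no nondegeneracy assumption on $W$.

The main obstacle is the lack of transversality. A KAM scheme needs lower bounds on $\om\cdot k+\lambda_a(\om)-\lambda_b(\om)$, where the $\lambda_a$ are the perturbed eigenvalues. For an unbounded perturbation $\partial_\om\lambda_a$ need not be bounded in $a$, so such a divisor need not move with $\om$. We therefore do not follow the $\lambda_a$ as functions of $\om$. We use instead that the Floquet operator
\begin{equation}\label{K}
K:=\om\cdot D_\theta+H_\eps(\theta),\qquad D_\theta:=-\im\partial_\theta,
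\end{equation}
is affine in $\om$. From this we deduce that, for most $\om$, two approximate eigenfunctions of $K$ with the same eigenvalue have nearly the same expectation of $D_\theta$ (Proposition \ref{virial}). Multiplying the approximate eigenfunctions by suitable factors $e^{\im k\cdot\theta}$, we put all these expectations inside one unit cube. Resonances with $k\ne0$ then become impossible, and the KAM iteration runs with no further exclusion of parameters.

\medskip
Let us review other related work. For $d=1$, reducibility of the harmonic oscillator was studied in \cite{C,Wang,GT,HW} for bounded perturbations and in \cite{Bam} for unbounded pseudodifferential ones. For $d\ge2$, the papers \cite{GP,LW} deal with decaying potentials when all the $\nu_j$ are equal, so that the spectrum consists of separated clusters. See \cite{EK,FG} for the torus and the sphere. Jian \cite{Jian} extended \cite{BGMR1} to polynomials with finitely differentiable coefficients, and growth of norms for polynomial perturbations is analysed in \cite{LZZ,LZ}. Bambusi, Langella and Montalto \cite{BLM} proved reducibility for a transport equation on $\T^d$ with dense gaps and unbounded perturbations. They obtain transversality by using the $d$ internal frequencies as additional parameters. We know of no earlier reducibility theorem for \eqref{schro} that covers general symbols when two of the $\nu_j$ are incommensurable, even for smoothing perturbations.

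Several of our tools are borrowed. The treatment of $Q$ by exact quantization is that of \cite{BGMR1}. The strategy of making the perturbation smoothing before the KAM iteration follows \cite{BBM,Bam,BGMR2}, and small divisors which lose space derivatives were handled in \cite{BBHM,BLM}. Energy dependent cutoffs and resonant blocks are used in \cite{PS,BL}. Resonances are removed by rotations far from the identity in \cite{E}. Lemma \ref{pencil} is a variant of the bound on the variation of a rational function in \cite{LT,Sp}. The expectation of $D_\theta$ is known in physics as a geometric phase, and is used to fix the Floquet gauge in \cite{SB}. What appears to be new is Proposition \ref{virial} and its use in place of transversality.

\medskip
For $s\in\R$ let $\cH^s$ be the completion of the Schwartz space $\cS$ for the norm $\|\psi\|_s=\|H_0^{s/2}\psi\|_{L^2}$. Equation \eqref{schro} is well posed in these spaces \cite{MR}.

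\begin{theorem}\label{main}
Assume \eqref{W} and fix $\beta_1,\beta_2>0$ with $\beta_1+\beta_2<1$. There are $\eps_*,C>0$ and, for $0<|\eps|<\eps_*$, a closed set $\cE_\eps\subset\cD$ with
$$\meas(\cD\setminus\cE_\eps)\le C|\eps|^{\beta_1},$$
such that the following holds for $\om\in\cE_\eps$. There are unitary operators $U_\om(\theta)$ on $L^2(\R^d)$, $\theta\in\T^n$, such that $\psi=U_\om(\om t)\varphi$ transforms \eqref{schro} into
$$\im\dot\varphi=H_\infty\varphi .$$
The operator $H_\infty$ is time independent, positive definite and selfadjoint with domain $\cH^2$. In particular its spectrum is discrete. Moreover, for all $s\in\R$:
\begin{itemize}
\item[(i)] $U_\om(\theta)^{\pm1}$ is strongly continuous in $\theta$ on $\cH^s$, and $\|U_\om(\theta)^{\pm1}\|_{\cL(\cH^s)}\le C_s$;
\item[(ii)] $\|U_\om(\theta)-1\|_{\cL(\cH^{s+2};\cH^s)}+\|H_\infty-H_0\|_{\cL(\cH^{s+2};\cH^s)}\le C_s|\eps|^{\beta_2}$;
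\item[(iii)] $U_\om\in C^r(\T^n;\cL(\cH^{s+2r+2};\cH^s))$ for every $r\in\N$.
\end{itemize}
The constants $C_s$ do not depend on $\eps,\om,\theta$.
\end{theorem}

\begin{remark}
If $W$ is a polynomial of degree at most two, one can choose $H_\infty$ unitarily equivalent, up to an additive constant, to $\sum_j\nu_j^\infty(x_j^2-\partial_{x_j}^2)$ with $|\nu^\infty_j-\nu_j|\le C|\eps|$, as in \cite{BGMR1}. See Remark \ref{poly}.
\end{remark}

\begin{remark}
The exponents are optimal up to the endpoint. In Appendix \ref{app} we show that reducibility with $\beta_1>1$ is false, and that the theorem is false if $\beta_1+\beta_2>1$. The bound on $U_\om-1$ is stated in \cite{BGMR1} with $\beta_2=1$. By the appendix, (ii) cannot hold with that exponent and constants uniform in $\om$, even for polynomials.
\end{remark}

\begin{remark}
The class \eqref{W} contains every smooth family of symmetric operators with Schwartz kernels, and unbounded symbols such as $f(\theta)\,x_1^2\xi_2\,(1+|z|^2)^{-2/3}$. It contains no multiplication operators other than polynomials, so Theorem \ref{main} does not imply the results of \cite{GP,LW}. We also do not treat finite regularity in $\theta$.
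\end{remark}

\begin{corollary}\label{cor}
Let $0<|\eps|<\eps_*$ and $\om\in\cE_\eps$. For all $s\ge0$ the solutions of \eqref{schro} satisfy
\begin{equation}\label{sob}
C_s^{-1}\|\psi(0)\|_s\le\|\psi(t)\|_s\le C_s\|\psi(0)\|_s,\qquad t\in\R .
\end{equation}
The operator $K$ has pure point spectrum. Its eigenvalues are $\om\cdot k+\lambda$, with $k\in\Z^n$ and $\lambda$ an eigenvalue of $H_\infty$.
\end{corollary}

\section{Proof}\label{sec2}

Changing the sign of $W$ if necessary, we take $\eps>0$. We set
\begin{equation}\label{param}
\gamma:=\eps^{\beta_1},\qquad\mu:=\eps^{\beta_2},\qquad\bar n:=n+d .
\end{equation}
Note that $\eps/\gamma=o(\mu)$ as $\eps\to0$. All objects below may depend on $(\eps,\om)$, but all constants and all boundedness statements are uniform in $(\eps,\om)$. Tori carry their normalized measure, and $|\cdot|$ is the Euclidean norm of a vector.

After rescaling $x_j$ by $\sqrt{\nu_j}$, the symbol of $H_0$ is $h_0=\sum_j\nu_j(x_j^2+\xi_j^2)$. Put
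$$\cN_j:=\tfrac12\big((x_j^2+\xi_j^2)^w-1\big),\qquad\Lambda:=1+\sum_j\cN_j,\qquad\br a:=1+a_1+\dots+a_d .$$
The Hermite functions $e_a$, $a\in\N^d$, satisfy $\cN_je_a=a_je_a$. From now on we use the equivalent norm $\|\psi\|_s=\|\Lambda^{s/2}\psi\|$.

Let $\Psi^m$ be the Fr\'echet space of Weyl operators with symbol in $S^m$. We use the following known facts; see \cite{He,Sh} for (P1) and (P2), \cite{CR} for (P3), and \cite[Theorem 1.2]{MR} for (P4).
\begin{itemize}
\item[(P1)] One has $\Psi^m\Psi^{m'}\subset\Psi^{m+m'}$, $[\Psi^m,\Psi^{m'}]\subset\Psi^{m+m'-2}$ and $\Psi^m\subset\cL(\cH^{s+m};\cH^s)$, continuously.
\item[(P2)] If $|f^{(j)}(t)|\le C_jt^{m-j}$ on $[1,\infty)$ for all $j$, then $f(\Lambda)\in\Psi^{2m}$. The map $f\mapsto f(\Lambda)$ is continuous, by the closed graph theorem.
\item[(P3)] If $\chi$ is a real polynomial of degree at most two with Hamiltonian flow $\phi^t_\chi$, then $e^{\im t\chi^w}f^we^{-\im t\chi^w}=(f\circ\phi_\chi^t)^w$.
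\item[(P4)] A symmetric $X\in\Psi^2$ generates a unitary group $e^{-\im tX}$ which is strongly continuous on each $\cH^s$. For $|t|\le1$ its norm on $\cH^s$ is bounded in terms of finitely many seminorms of $X$.
\end{itemize}

\begin{definition}
A family of unitary operators $U(\theta)$ is \emph{admissible} if $U^{\pm1}\psi\in C^\infty(\T^n;\cS)$ for $\psi\in\cS$ and, for all $s\in\R$,
\begin{align*}
\|\partial_\theta^\alpha U^{\pm1}\|_{\cL(\cH^{s+2|\alpha|};\cH^s)}&\le C_{s,\alpha}\quad\text{for all }\alpha,\\
\|\partial_\theta^\alpha(U^{\pm1}-1)\|_{\cL(\cH^{s+2};\cH^s)}&\le C_s\mu\quad\text{for }|\alpha|\le1 .
\end{align*}
A family $R(\theta)$ is \emph{negligible} if $\|\partial^\alpha_\theta R\|_{\cL(\cH^{-N};\cH^N)}\le C_{N,\alpha}\eps^N$ for all $N,\alpha$. An orthonormal basis $(f_a)_{a\in\N^d}$ of $L^2$ is \emph{adapted} if, for each $s\in\R$, $\|\psi\|_s^2$ is equivalent to $\sum_a\br a^s|\br{f_a,\psi}|^2$.
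\end{definition}

Products of admissible families are admissible, and conjugation by an admissible family preserves negligibility. A family $R$ is negligible if and only if the Fourier coefficients of its entries in an adapted basis satisfy, for all $N$,
\begin{equation}\label{negl}
|\hat R_{ab}(k)|\le C_N\,\eps^N(|k|+\br a+\br b)^{-N}.
\end{equation}

\begin{lemma}\label{adm}
(a) If $X(\theta)$ is symmetric and $\mu^{-1}X$ is bounded in $C^\infty(\T^n;\Psi^2)$, then $e^{-\im tX}$ is admissible, uniformly for $|t|\le1$.

(b) If $(f_a)$ is adapted and $k_a\in\Z^n$ satisfy $|k_a|\le C\mu\br a$, then $G(\theta)f_a:=e^{\im k_a\cdot\theta}f_a$ defines an admissible family, and $G^*(\om\cdot D_\theta)G=\om\cdot D_\theta+\diag(\om\cdot k_a)$.
\end{lemma}

\begin{proof}
By (P4) and Duhamel's formula, on $\cS$ we have
$$e^{-\im X}-1=-\im\int_0^1e^{-\im tX}X\,dt,\qquad\partial_{\theta_j}e^{-\im X}=-\im\int_0^1e^{-\im(1-t)X}(\partial_{\theta_j}X)e^{-\im tX}dt .$$
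Iterating the second formula gives (a). Part (b) follows by differentiating the entries and using $|e^{\im k\cdot\theta}-1|\le2|k|$ for $k\in\Z^n$.
\end{proof}

Theorem \ref{main} results from the next three statements, which hold for $\eps$ small. The first one reduces the quadratic part. It provides a Diophantine condition only outside a thin cone.

\begin{theorem}\label{classical}
There is a Borel set $\cE'\subset\cD$ with $\meas(\cD\setminus\cE')\le C\gamma$ such that the following holds for $\om\in\cE'$. There is a map $\Phi:\T^n\to{\rm Sp}(2d)$, with $\|\Phi-1\|_{C^r}\le C_r\eps/\gamma$ for all $r$, such that $z=\Phi(\om t)z'$ transforms the Hamilton equations of $h_0+\eps Q(\om t)$ into those of a time independent quadratic form $h_\infty=h_0+O(\eps)$. In suitable orthogonal symplectic coordinates $h_\infty=\frac12\sum_j\Omega_j(x_j^2+\xi_j^2)$, with $|\Omega_j-2\nu_j|\le C\eps$. Moreover, with $\tau_0:=\bar n+1$,
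\begin{equation}\label{cone}
|\om\cdot k+\Omega\cdot l|\ge\gamma\,|(k,l)|^{-\tau_0}\qquad\text{for all }(k,l)\in\Z^n\times\Z^d\text{ with }|k|>\mu|l| .
\end{equation}
\end{theorem}

The second one removes the time dependence up to a negligible term. Identities between Floquet operators are understood on $C^\infty(\T^n;\cS)$.

\begin{theorem}\label{smoothing}
For $\om\in\cE'$ there are an admissible family $\cV$, an adapted basis $(f_a)$, real numbers $\lambda_a$ and a symmetric negligible family $R$ such that
\begin{equation}\label{form}
\cV^*K\cV=\om\cdot D_\theta+H_*+R,\qquad H_*f_a=\lambda_af_a,\qquad\|H_*-H_0\|_{\cL(\cH^{s+2};\cH^s)}\le C_s\mu\quad\forall s .
\end{equation}
\end{theorem}

Since $\lambda_a=\br{f_a,H_0f_a}+O(\mu\br a)$, property \eqref{form} implies
\begin{equation}\label{ell}
C^{-1}\br a\le\lambda_a\le C\br a .
\end{equation}
The third statement removes $R$. It requires no regularity of $\cV$, $H_*$ or $R$ with respect to $\om$.

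\begin{theorem}\label{quantum}
There is a Borel set $\cE''\subset\cD$ with $\meas(\cD\setminus\cE'')\le C\eps$ such that, for $\om\in\cE'\cap\cE''$, the objects in \eqref{form} can be chosen so that the following holds. There are an admissible family $U$ and a symmetric operator $S_\infty$, independent of $\theta$, with
$$U^*KU=\om\cdot D_\theta+H_*+S_\infty,\qquad\|S_\infty\|_{\cL(\cH^{-N};\cH^N)}\le C_N\eps^5\quad\forall N .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cE_\eps$ be a compact subset of $\cE'\cap\cE''$ whose complement in this set has measure at most $\eps$. Put $U_\om:=U$ and $H_\infty:=H_*+S_\infty$. By \eqref{ell}, $H_\infty$ is positive definite and selfadjoint on $\cH^2$. Theorem \ref{quantum} gives $H_\eps U-\im\,\om\cdot\partial_\theta U=UH_\infty$, which is the required conjugation. Items (i) and (ii) follow from admissibility, the density of $\cS$, and \eqref{form}. Item (iii) follows from the bounds on the derivatives of $U$ of order at most $r+1$.
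\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $j\in\N$ the operator $H_\infty^j-H_*^j$ is bounded on $L^2$, because each term of its expansion contains a factor $S_\infty$. Since $H_\infty\ge C^{-1}$, the norm $\|H_\infty^j\psi\|$ is equivalent to $\|\psi\|_{2j}$. Hence $e^{-\im tH_\infty}$ is bounded uniformly in $t$ on $\cH^{2j}$, and by interpolation on $\cH^s$ for $s\ge0$. Now \eqref{sob} follows from (i) and $\psi(t)=U(\om t)e^{-\im tH_\infty}U(0)^*\psi(0)$. If $(g_a)$ is an orthonormal eigenbasis of $H_\infty$, the functions $e^{\im k\cdot\theta}U(\theta)g_a$ form an orthonormal eigenbasis of $K$.
\end{proof}

\section{A classical KAM result}\label{sec3}

We prove Theorem \ref{classical}, a quantitative variant of the classical theorem in \cite{BGMR1}. The iteration is a standard Nash--Moser scheme. We write it at fixed $\om$ and for possibly infinite matrices, since it is used again in Section \ref{sec5}.

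\subsection{General strategy}

The index set is either $\{1,\dots,2d\}$ with weights $w_a=1$, or $\N^d$ with weights $w_a=\br a$. For a matrix valued function $P$ on $\T^n$ and $s\ge0$ let
$$|P|_s:=\sum_{k,a,b}\max(|k|,w_a,w_b)^s\,|\hat P_{ab}(k)| .$$
Let $\Pi_L$ retain the coefficients with $\max(|k|,w_a,w_b)\le L$. Then
\begin{equation}\label{trunc}
|\Pi_LP|_s\le L^s|P|_0,\qquad|P-\Pi_LP|_0\le L^{-s}|P|_s .
\end{equation}
We also have $|P_1\cdots P_j|_s\le j^s\sum_i|P_i|_s\prod_{i'\ne i}|P_{i'}|_0$. Summing the exponential series gives, for $|X|_0\le1$,
\begin{equation}\label{tame}
|e^{-X}Fe^X-F|_s\le C_s\big(|F|_s|X|_0+|F|_0|X|_s\big).
\end{equation}

We start from an operator $\om\cdot\partial_\theta+A_0+P_0(\theta)$, where $A_0$ is constant, and diagonal in the infinite case. Let $L_m:=2^{(3/2)^m}$ for $m\ge-1$, and fix $\gamma_*,\tau>0$. Given $A_m$ and $P_m$, \emph{step $m$} consists in finding $X_m(\theta)$ and a constant $Y_m$, both in the range of $\Pi_{L_m}$, with
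\begin{equation}\label{hom}
\om\cdot\partial_\theta X_m+[A_m,X_m]=Y_m-\Pi_{L_m}P_m,\qquad|Y_m|_0\le|P_m|_0,\qquad|X_m|_0\le\frac{L_m^\tau}{\gamma_*}|P_m|_0 .
\end{equation}
Writing $\Delta_tF:=e^{-tX_m}Fe^{tX_m}-F$, we then put $A_{m+1}:=A_m+Y_m$ and
\begin{equation}\label{new}
P_{m+1}:=(P_m-\Pi_{L_m}P_m)+\Delta_1P_m+\int_0^1\Delta_t(Y_m-\Pi_{L_m}P_m)\,dt .
\end{equation}
With $\Phi_0:=1$ and $\Phi_m:=e^{X_0}\cdots e^{X_{m-1}}$, Taylor's formula gives
\begin{equation}\label{conj}
\om\cdot\partial_\theta\Phi_m+(A_0+P_0)\Phi_m=\Phi_m(A_m+P_m).
\end{equation}

\subsection{Iterative lemma}

\begin{lemma}\label{iter}
Suppose that $|P_0|_s\le M_s\gamma_*\mu_*$ for all $s\ge0$, with $\mu_*$ small enough. If steps $0,\dots,m-1$ have been performed, then for all $s,N$
$$|P_m|_0\le C_N\gamma_*\mu_*L_m^{-N},\qquad|\Phi_m^{\pm1}-1|_s\le C_s\mu_*,\qquad|A_m-A_0|_s\le C_s\gamma_*\mu_* .$$
The constants and the smallness threshold depend only on $\tau$ and $(M_s)$. If all steps can be performed, then $\Phi_m^{\pm1}-1$ and $A_m-A_0$ converge in every norm $|\cdot|_s$, and the limits satisfy \eqref{conj} with $P_\infty=0$.
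\end{lemma}

\begin{proof}
Let $y_j(s):=|P_j|_s/\gamma_*$, $y_j:=y_j(0)$ and $x_j:=L_j^\tau y_j$. If $x_j\le1$, then \eqref{trunc}--\eqref{new} give
$$y_{j+1}\le L_j^{-s}y_j(s)+CL_j^\tau y_j^2,\qquad y_{j+1}(s)\le(1+C_sx_j)y_j(s)+C_sL_j^sx_jy_j .$$
Suppose that $\sum_{i\le j}x_i\le1$. The second inequality with $s=0$ gives $y_i\le C\mu_*$ for $i\le j$. For general $s$ it then gives $y_j(s)\le C_s\mu_*L_{j-1}^s=C_s\mu_*L_j^{2s/3}$. Taking $s=9N/2$ in the first inequality, we obtain
\begin{equation}\label{rec}
y_{j+1}\le C'_N\mu_*L_{j+1}^{-N}+CL_j^\tau y_j^2\qquad\text{for all }N\ge0 .
\end{equation}
For $N\ge N_0:=2\tau+2$ we have $L_j^{\tau-2N}\le L_{j+1}^{-N-2/3}$. Let $C_*:=2C'_{N_0}+2^{N_0}M_0$. For $\mu_*$ small, induction on $j$ shows that $y_j\le C_*\mu_*L_j^{-N_0}$ and $\sum_{i\le j}x_i\le1$. Next, if the bound $y_j\le C_N\mu_*L_j^{-N}$ holds for some $N\ge N_0$ and all $j$, then \eqref{rec} gives it for $N+2/3$, with no new smallness condition. So it holds for all $N$.

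By \eqref{trunc} and \eqref{hom} we get $|X_j|_s+\gamma_*^{-1}|Y_j|_s\le C_s\mu_*L_j^{-1}$. The remaining claims follow by summation.
\end{proof}

\subsection{Homological equation}

Let $J$ be the standard symplectic matrix. The Hamilton equations of $h_0+\eps Q$ read $\dot z+(A_0+P_0(\om t))z=0$, with $A_0=-J\nabla^2h_0$ and $P_0=-\eps J\nabla^2Q$. We apply Lemma \ref{iter} with $\gamma_*=\gamma$ and $\mu_*=\eps/\gamma$.

Split ${\rm sp}(2d)=\mathfrak u\oplus\mathfrak p$ into antisymmetric and symmetric matrices. An element of $\mathfrak u$ has the form $A=-JS$, with $S$ symmetric and commuting with $J$. Such an $S$ is diagonalized by an orthogonal symplectic matrix, and has eigenvalues $\Omega_1\le\dots\le\Omega_d$, each repeated twice. The eigenvalues of $A$ are $\pm\im\Omega_j$. The map $[A,\cdot]$ is skew-adjoint for the Hilbert--Schmidt product. Its eigenvalues are $\im(\Omega_i-\Omega_j)$ on $\mathfrak u$ and $\pm\im(\Omega_i+\Omega_j)$ on $\mathfrak p$.

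Let $\cD_0:=\cD$. Suppose that for $\om\in\cD_m$ the first $m$ steps have been performed, with $A_m\in\mathfrak u$ and $P_m(\theta)\in{\rm sp}(2d)$. The frequencies of $A_m$ satisfy $\Omega^m=2\nu+O(\eps)$. Let $\cD_{m+1}$ be the set of $\om\in\cD_m$ such that
\begin{equation}\label{melcl}
|\om\cdot k+\Omega^m(\om)\cdot l|\ge\gamma L_m^{-n-1}\qquad\text{for }0<|k|\le L_m,\quad l\in\Z^d,\ |l|\le2 .
\end{equation}
Take for $Y_m$ the $\mathfrak u$-component of the average of $P_m$. For $\om\in\cD_{m+1}$, division of the Fourier coefficients solves \eqref{hom} with $X_m(\theta)\in{\rm sp}(2d)$ and a suitable $\tau=\tau(n,d)$. Here constants are absorbed using $L_m\ge2$, and for $k=0$ only the divisors $\Omega_i^m+\Omega_j^m\ge\gamma$ occur. All objects are continuous in $\om$ on their domains, so the sets $\cD_m$ are Borel.

\begin{lemma}\label{lip}
For $\om,\om'\in\cD_m$ one has $|\Omega^m(\om)-\Omega^m(\om')|\le C(\eps/\gamma)|\om-\om'|+C\eps L_m^{-n-1}$.
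\end{lemma}

\begin{proof}
Denote by primes the objects at $\om'$, and let $\Theta:=\Phi_m^{-1}\Phi'_m$. By \eqref{conj},
$$\om\cdot\partial_\theta\Theta=\Theta(A'_m+P'_m)-(A_m+P_m)\Theta+\Phi_m^{-1}(\om-\om')\cdot\partial_\theta\Phi'_m .$$
Average over $\theta$. The average $\bar\Theta$ is close to $1$, so Lemma \ref{iter} gives $\bar\Theta A'_m\bar\Theta^{-1}=A_m+B$ with $\|B\|\le C(\eps/\gamma)|\om-\om'|+C\eps L_m^{-n-1}$. Since $A_m$ is normal, for $0\le t\le1$ the spectrum of $A_m+tB$ lies within $\|B\|$ of that of $A_m$. By continuity in $t$, the eigenvalues of $A_m$ and $A'_m$ can be paired at distance at most $4d\|B\|$. Both spectra lie on the imaginary axis, so the pairing in increasing order satisfies the same bound.
\end{proof}

\subsection{Passage to the limit and proof of Theorem \ref{classical}}

Fix $(k,l)$ as in \eqref{melcl}. By Lemma \ref{lip}, two points of $\cD_m$ which violate that inequality and lie on a line parallel to $k$ are at distance at most $C\gamma L_m^{-n-1}$. Fubini's theorem and summation over $(k,l)$ give $\meas(\cD_m\setminus\cD_{m+1})\le C\gamma L_m^{-1}$. Hence the complement of $\cD_\infty:=\bigcap_m\cD_m$ has measure at most $C\gamma$.

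On $\cD_\infty$, Lemma \ref{iter} provides $\Phi:=\lim\Phi_m$ and $-J\nabla^2h_\infty:=\lim A_m\in\mathfrak u$ with the stated estimates. By Lemma \ref{lip}, $\Omega:=\lim\Omega^m$ is Lipschitz on $\cD_\infty$ with constant $C\eps/\gamma\le\mu/2$. Let $|k|>\mu|l|$. Between two points $\om,\om'\in\cD_\infty$ on a line parallel to $k$, the function $\om\cdot k+\Omega\cdot l$ changes by at least $|k||\om-\om'|/2$. So the inequality in \eqref{cone} fails on a set of measure at most $C\gamma|(k,l)|^{-\tau_0}$. This is summable over $(k,l)$, and we obtain $\cE'$ by removing these sets. \qed

\section{A smoothing result}\label{sec4}

We prove Theorem \ref{smoothing}. Let $\om\in\cE'$. As $\Phi(\theta)$ is close to $1$, it is the time one flow of a quadratic form $\chi(\theta)$ whose coefficients are $O(\eps/\gamma)$ in every $C^r$ norm. By Lemma \ref{adm}, $U_1:=e^{-\im\chi^w}$ is admissible. By (P3) and Duhamel's formula, $U_1^*(H_0+\eps Q^w)U_1-\im U_1^*\om\cdot\partial_\theta U_1$ is the Weyl quantization of the classically transformed quadratic form, which is $h_\infty$. This is the exact correspondence used in \cite[Section 2]{BGMR1}. Thus
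$$U_1^*KU_1=K_0+V_1,\qquad K_0:=\om\cdot D_\theta+h_\infty^w,\qquad V_1:=\eps(V\circ\Phi)^w,$$
and $\eps^{-1}V_1$ is bounded in $C^\infty(\T^n;\Psi^\rho)$.

In this section $\cN_j$ and $e_a$ refer to the orthogonal symplectic coordinates which diagonalize $h_\infty$. This changes neither $\Lambda$ nor the classes $\Psi^m$, and gives $h^w_\infty=\sum_j\Omega_j(\cN_j+\frac12)$. We put
$$\varpi:=(\om,\Omega)\in\R^{\bar n},\qquad\sigma:=(2-\rho)/4,\qquad\delta:=\eps/\mu,\qquad m_{ab}:=\min(\br a,\br b).$$

\subsection{Homological equation}

For $F\in C^\infty(\T^n;\Psi^m)$ and $q=(k,l)\in\Z^{\bar n}$ define, as in \cite{BGMR2},
$$F_q(\theta):=\int_{\T^n\times\T^d}e^{-\im(k\cdot\phi+l\cdot\phi')}\,e^{\im\phi'\cdot\cN}F(\theta+\phi)\,e^{-\im\phi'\cdot\cN}\,d\phi\,d\phi' .$$
By (P3), conjugation by $e^{\im\phi'\cdot\cN}$ rotates the symbol. Integration by parts then shows that each seminorm of $F_q$ in $C^\infty(\T^n;\Psi^m)$ decays faster than any power of $|q|$, uniformly for $F$ in a bounded set. The entries of $F_q$ in the basis $(e_a)$ are $\hat F_{ab}(k)e^{\im k\cdot\theta}$ if $a-b=l$, and zero otherwise. Hence $F=\sum_qF_q$ and $[K_0,F_q]=(\varpi\cdot q)F_q$.

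\begin{remark}\label{poly}
If $W$ is a polynomial of degree at most two, then $V_1$ has an affine symbol and only modes with $|l|\le1$ occur. For $q\ne0$ their divisors are bounded below by \eqref{cone} if $k\neq0$, and by $\Omega_1$ if $k=0$. So $X:=\sum_{q\ne0}(V_1)_q/(\im\varpi\cdot q)$ is $O(\eps/\gamma)$, and $e^{\im X}(K_0+V_1)e^{-\im X}-K_0$ is a scalar function of $\theta$ of size $O(\eps)$. A second step of the same kind replaces this function by its average. This proves Theorem \ref{main} with $H_\infty=h_\infty^w+{\rm const}$.
\end{remark}

We return to the general case. Define Fr\'echet spaces of families indexed by $(\eps,\om)$:
\begin{align*}
\cF_j&:=\{F:\ \mu^{-j}F\text{ is bounded in }C^\infty(\T^n;\Psi^{2-2\sigma j})\},\\
\cG_j&:=\{F:\ \delta^{-1}\mu^{-j}F\text{ is bounded in }C^\infty(\T^n;\Psi^{2-2\sigma(j+1)})\}.
\end{align*}
Then $V_1\in\cG_1$ and $\cG_j\subset\cF_j$. By (P1),
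\begin{equation}\label{grad}
[\cF_i,\cF_j]\subset\cF_{i+j},\qquad[\cF_i,\cG_j]\subset\cG_{i+j},\qquad[K_0,\cF_j]\subset\cF_j .
\end{equation}
Fix a real function $\zeta\in C_c^\infty((-1,1))$ equal to $1$ near $0$.

\begin{lemma}\label{homps}
For symmetric $F\in\cG_j$ there are symmetric $X\in\cF_j$ and $Z\in\cG_j$ with $\im[X,K_0]+F=Z$, and with $\hat Z_{ab}(k)=0$ whenever $|\varpi\cdot(k,a-b)|>\delta\,m_{ab}^{-\sigma}$.
\end{lemma}

\begin{proof}
Let $g(u):=(1-\zeta(u))/u$, with $g(0)=0$, and let $y_q:=\varpi\cdot q/\delta$. Put
$$Z':=\sum_q\zeta(y_q\Lambda^\sigma)F_q,\qquad X':=\frac{\Lambda^\sigma}{\im\delta}\sum_qg(y_q\Lambda^\sigma)F_q .$$
The functions $(u\partial_u)^r\zeta$ and $(u\partial_u)^rg$ are bounded for every $r$. By (P2), $\zeta(y\Lambda^\sigma)$ and $g(y\Lambda^\sigma)$ are therefore bounded in $\Psi^0$, uniformly in $y\in\R$. So $Z'\in\cG_j$ and $X'\in\cF_j$. Since $\Lambda$ commutes with $K_0$, we have $\im[X',K_0]+F=Z'$. Take for $X$ and $Z$ the symmetric parts of $X'$ and $Z'$.
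\end{proof}

\subsection{Normal form}

Set
$$\tau_1:=2\bar n(\tau_0+1),\qquad\sigma_1:=\tfrac12\min(\sigma,1-\beta_1-\beta_2),\qquad\kappa:=\frac{\sigma_1}{2\tau_1}.$$
A triple $(k,a,b)\in\Z^n\times\N^d\times\N^d$ is called \emph{resonant} if $q=(k,a-b)$ satisfies
\begin{equation}\label{res}
|\varpi\cdot q|\le\delta\,m_{ab}^{-\sigma},\qquad|q|\le(m_{ab}/\eps)^\kappa .
\end{equation}
In this case $(-k,b,a)$ is resonant too.

\begin{proposition}\label{nf}
There is an admissible $U_2$ with $U_2^*(K_0+V_1)U_2=K_0+Z+R_1$, where $Z$ and $R_1$ are symmetric and $R_1$ is negligible. The coefficients $\hat Z_{ab}(k)$ vanish on nonresonant triples, and for all $N$
\begin{equation}\label{Zest}
|\hat Z_{ab}(k)|\le C_N\,\eps\,m_{ab}\,(1+|k|+|a-b|)^{-N}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\ad_X:=\im[X,\cdot]$. As a formal series in $t$,
\begin{equation}\label{formal}
\exp\Big(\sum_{j\ge1}t^j\ad_{X_j}\Big)(K_0+tV_1)=K_0+\sum_{j\ge1}t^j\big(\im[X_j,K_0]+W_j\big),
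\end{equation}
where $W_1=V_1$. For $j\ge2$, $W_j$ is a finite real combination of terms $\ad_{X_{j_1}}\cdots\ad_{X_{j_r}}B$ with $r\ge1$ and $j_0+\dots+j_r=j$. Here either $B=\im[X_{j_0},K_0]$, or $B=V_1$ and $j_0=1$. We define $X_j\in\cF_j$ and $Z_j\in\cG_j$ recursively by applying Lemma \ref{homps} to $W_j$. This is possible: for $j_0<j$ we have $\im[X_{j_0},K_0]=Z_{j_0}-W_{j_0}\in\cG_{j_0}$, so $W_j\in\cG_j$ by \eqref{grad}.

We sum the $X_j$ by Borel's method. Let $\vartheta_j:=(1-\zeta)(c_j\Lambda/\eps)$ with $c_j>0$. The operator $1-\vartheta_j$ vanishes for $\eps\le c_j$, and is bounded in every $\Psi^{-N}$ for $c_j<\eps<1$. So $\vartheta_jX_j\vartheta_j-X_j$ belongs to all the $\cF_i$. Moreover $\vartheta_j$ is bounded in $\Psi^0$ uniformly in $c_j$. Since $\mu t^{-\sigma}\le(\eps/t)^{\min(\beta_2,\sigma)}$ for $t\ge1$, (P2) shows that $\mu\vartheta_j\to0$ in $\Psi^{2\sigma}$ as $c_j\to0$, uniformly in $\eps$. Hence $\vartheta_jX_j\vartheta_j\to0$ in $\cF_{j-1}$ as $c_j\to0$. If the $c_j$ decrease fast enough, $X:=\sum_j\vartheta_jX_j\vartheta_j$ therefore satisfies $X-\sum_{j<M}X_j\in\cF_M$ for all $M\ge1$.

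The family $U_2:=e^{-\im X}$ is admissible by Lemma \ref{adm}. Let $F:=U_2^*(K_0+V_1)U_2-K_0$. Taylor's formula gives
$$K_0+F=\sum_{r<M}\frac{\ad_X^r(K_0+V_1)}{r!}+\int_0^1\frac{(1-t)^{M-1}}{(M-1)!}\,e^{\im tX}\ad_X^M(K_0+V_1)\,e^{-\im tX}dt .$$
By \eqref{grad} and \eqref{formal}, the finite sum equals $K_0+\sum_{j<M}Z_j$ modulo $\cF_M$, and $\ad_X^M(K_0+V_1)\in\cF_M$. By Lemma \ref{adm}, the $\theta$-derivatives of order $r$ of $F-\sum_{j<M}Z_j$ are then $O(\mu^M)$ in $\cL(\cH^s;\cH^{s+2\sigma M-2-2r})$ for every $s$. So, for any given $N$, this difference satisfies \eqref{negl} once $M$ is large.

Each $Z_j$ satisfies \eqref{Zest}, because $\eps^{-1}(Z_j)_q$ decays rapidly in $\Psi^2$. Its coefficients vanish if the first inequality in \eqref{res} fails. If the second one fails, then $\eps^{-1}+|k|+\br a+\br b\le C|q|^{1/\kappa}$, and \eqref{Zest} implies \eqref{negl}. It remains to define $Z$ as the part of $F$ carried by the resonant triples, and $R_1:=F-Z$.
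\end{proof}

\subsection{Resonant blocks}

The vector $\varpi$ may be resonant or Liouville, so $Z$ may still depend on $\theta$. The next two lemmas show that this dependence is of a very simple kind.

\begin{lemma}\label{lattice}
Let $T$ be larger than a constant depending on $\bar n$. Let $E_T$ be the real span of the vectors $q\in\Z^{\bar n}$ with $|q|\le T$ and $|\varpi\cdot q|\le\gamma T^{-\tau_1}$. Then, with $C$ independent of $T$,
$$|k|\le C\mu|l|,\qquad|\Omega\cdot l|\le C(\gamma+\mu)|l|\qquad\text{for all }(k,l)\in E_T .$$
\end{lemma}

\begin{proof}
Assume $E_T\ne\{0\}$ and choose a basis $q_1,\dots,q_r$ among these vectors. Its Gram determinant $\Delta$ is an integer in $[1,T^{2\bar n}]$. The cofactors $\Delta_{ij}$ of the Gram matrix are integers bounded by $CT^{2\bar n-2}$. The orthogonal projection $\pi$ onto $E_T$ is given by
$$\Delta\,\pi y=\sum_{i,j}\Delta_{ij}\,(y\cdot q_j)\,q_i .$$
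In particular $\Delta|\pi\varpi|\le C\gamma T^{2\bar n-1-\tau_1}<\gamma T^{-2\bar n\tau_0}$.

Let $y$ be one of the first $n$ coordinate vectors, and let $q'=(k',l'):=\Delta\pi y$. This is an integer vector with $|q'|\le T^{2\bar n}$ and $|\varpi\cdot q'|\le\Delta|\pi\varpi|<\gamma T^{-2\bar n\tau_0}$. By \eqref{cone} we must have $|k'|\le\mu|l'|$. Hence $\Delta|\pi y|^2=y\cdot q'\le\mu\Delta|\pi y|$, that is, $|\pi y|\le\mu$.

Every $q=(k,l)\in E_T$ thus satisfies $|k|\le\sqrt n\,\mu|q|$, which gives the first bound. The second follows from $|\Omega\cdot l|\le|\pi\varpi||q|+|\om||k|$.
\end{proof}

Draw an edge from $b$ to $a$ with label $k$ for each resonant triple $(k,a,b)$. Loops and multiple edges are allowed. The connected components of this graph on $\N^d$ are called \emph{blocks}.

\begin{lemma}\label{blocks}
If $a,b$ lie in the same block, then $\br b\le C_0\br a$, where $C_0:=4\nu_d/\nu_1$. There are $k_a\in\Z^n$ with $|k_a|\le C\mu\br a$ such that $k=k_a-k_b$ for every resonant triple $(k,a,b)$.
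\end{lemma}

\begin{proof}
Put $t_a:=\br a/\eps$. Let $(k,a,b)$ be resonant, $q=(k,a-b)$ and $t=\min(t_a,t_b)$. Since $\delta=\gamma\eps^{1-\beta_1-\beta_2}$, we have $|\varpi\cdot q|\le\gamma t^{-2\sigma_1}$. Also $\max(t_a,t_b)\le t+\sqrt d\,t^{1+\kappa}\le t^2$, because $t\ge1/\eps$. So for either endpoint $c\in\{a,b\}$,
\begin{equation}\label{edge}
|q|\le t_c^\kappa,\qquad|\varpi\cdot q|\le\gamma\,t_c^{-\sigma_1}.
\end{equation}

Fix $a^0\in\N^d$. Let $T:=(C_0t_{a^0})^\kappa$ and $\Sigma:=\{c:C_0^{-1}\le\br c/\br{a^0}\le C_0\}$. For $\eps$ small, \eqref{edge} and $\kappa\tau_1=\sigma_1/2$ show that $q\in E_T$ for every edge with an endpoint in $\Sigma$.

Consider a path from $a^0$ to $b$ whose vertices, except possibly the last, lie in $\Sigma$. If $k$ is the sum of its labels, then $(k,b-a^0)\in E_T$. By Lemma \ref{lattice},
$$|\Omega\cdot(b-a^0)|\le C(\gamma+\mu)|b-a^0|\le\tfrac13\,\Omega\cdot(b+a^0).$$
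Hence $\frac12\Omega\cdot a^0\le\Omega\cdot b\le2\,\Omega\cdot a^0$, and so $b\in\Sigma$. By induction on the length of the path, the block of $a^0$ is contained in $\Sigma$. This is the first claim.

For any path from $a^0$ to $b$, Lemma \ref{lattice} now gives $|k|\le C\mu|b-a^0|$. In particular the labels of a closed path add up to zero. Choose one base point $a^0$ in each block, and let $k_b$ be the sum of the labels along any path from $a^0$ to $b$. These vectors have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smoothing}]
By Lemma \ref{blocks}, $Z$ is block diagonal and $Z_{ab}(\theta)=Z_{ab}(0)e^{\im(k_a-k_b)\cdot\theta}$. The family $Ge_a:=e^{\im k_a\cdot\theta}e_a$ is admissible, and
$$G^*(K_0+Z)G=\om\cdot D_\theta+H_*,\qquad H_*:=h_\infty^w+\diag(\om\cdot k_a)+Z(0).$$
Schur's test and \eqref{Zest} give $\|Z(0)\|_{\cL(\cH^{s+2};\cH^s)}\le C_s\eps$, so $H_*$ satisfies the estimate in \eqref{form}. Diagonalize $H_*$ on each of the finite blocks, and index the orthonormal eigenvectors $f_a$ by the elements of the block. This basis is adapted, since the weights $\br a$ are comparable within a block. Take $\cV:=U_1U_2G$ and $R:=G^*R_1G$.
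\end{proof}

\section{A quantum KAM result}\label{sec5}

We prove Theorem \ref{quantum}. We work in $L^2(\T^n;L^2(\R^d))$, with norm $\|\cdot\|$, and identify elements of $L^2(\R^d)$ with constant functions. Let
$$\|u\|_{(r)}:=\|(|D_\theta|+\Lambda)^ru\|,\qquad p(u):=\br{u,D_\theta u}\in\R^n .$$
We have $\|Ku\|\le C\|u\|_{(1)}$. By the Leibniz rule, admissible families are bounded for $\|\cdot\|_{(r)}$, $r\in\N$. For unit vectors $u,u'$,
\begin{equation}\label{p}
p(e^{\im k\cdot\theta}u)=k+p(u),\qquad|p(u)-p(u')|\le C\|u-u'\|_{(1)} .
\end{equation}

\subsection{The set of frequencies}

\begin{lemma}\label{pencil}
Let $A,B$ be Hermitian $\ell\times\ell$ matrices, $y>0$, and $\Gamma(t):=(A+tB-\im y)^{-1}$. Then
$$\int_\R\|\Gamma(t)B\,\Gamma(t)\|\,dt\le8\ell^3/y .$$
\end{lemma}

\begin{proof}
We have $\Gamma B\Gamma=-\Gamma'$. By Cramer's rule, the real and imaginary parts of an entry of $\Gamma$ are quotients of real polynomials of degree at most $2\ell$. Each of them is bounded by $1/y$ and, unless constant, takes each value at most $2\ell$ times. Its total variation is therefore at most $4\ell/y$. Sum over these $2\ell^2$ functions.
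\end{proof}

Put $\tau_2:=6\bar n+1$ and $r_0:=2\tau_2+1$.

\begin{proposition}\label{virial}
There is a Borel set $\cE''\subset\cD$ with $\meas(\cD\setminus\cE'')\le C\eps$ such that the following holds for $\om\in\cE''$. Let $\lambda\in\R$, $0<\eta\le1$, and let $u,v$ be unit vectors with
$$\|(K-\lambda)u\|,\ \|(K-\lambda)v\|\le\eta,\qquad\|u\|_{(r_0)},\ \|v\|_{(r_0)}\le M .$$
Then $|p(u)-p(v)|\le C\eps^{-1}M^2\eta^{1/2}$.
\end{proposition}

\begin{proof}
For $L=1,2,4,\dots$ let $\pi_L$ be the spectral projector on $\{|D_\theta|+\Lambda\le L\}$, and let $K_L:=\pi_LK\pi_L$. The tensor square of the range of $\pi_L$ has dimension at most $CL^{2\bar n}$. On it consider the Hermitian operators
$$\mathcal A:=K_L\otimes1-1\otimes K_L,\qquad B_j:=D_{\theta_j}\otimes1-1\otimes D_{\theta_j}.$$
The operator $\mathcal A$ is affine in $\om$, with $\partial_{\om_j}\mathcal A=B_j$. Let $y:=L^{-2\tau_2}$ and $\Gamma:=(\mathcal A-\im y)^{-1}$. Lemma \ref{pencil} in the variable $\om_j$ gives
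$$\int_\cD y^2\|\Gamma B_j\Gamma\|\,d\om\le CL^{6\bar n}y=CL^{-\tau_2-1}.$$
Let $\cE''$ be the set where $y^2\|\Gamma B_j\Gamma\|\le\eps^{-1}L^{-\tau_2}$ for all $L$ and $j$. By Chebyshev's inequality its complement has measure at most $\sum_LC\eps/L\le C\eps$. Since $\br{F,B_jF}=\br{(\mathcal A+\im y)F,\Gamma B_j\Gamma(\mathcal A-\im y)F}$, for $\om\in\cE''$ and all $F$ we get
\begin{equation}\label{vir}
|\br{F,B_jF}|\le\eps^{-1}y^{1/2}\big(\|F\|^2+y^{-2}\|\mathcal AF\|^2\big).
\end{equation}

Given $u,v$, choose $L$ with $\eta\le y\le2^{2\tau_2}\eta$, and let $u_L:=\pi_Lu$, $v_L:=\pi_Lv$. Note that $M\ge1$. We have $\|u-u_L\|_{(1)}\le ML^{1-r_0}=My$. Hence
$$(K_L-\lambda)u_L=\pi_L(K-\lambda)u-\pi_LK(u-u_L)$$
has norm at most $CMy$, and the same holds for $v_L$. So $F:=u_L\otimes v_L$ satisfies $\|F\|\le1$ and $\|\mathcal AF\|\le CMy$. On the other hand,
$$\br{F,B_jF}=p_j(u_L)\|v_L\|^2-\|u_L\|^2p_j(v_L)=p_j(u)-p_j(v)+O(M^2y).$$
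The claim follows from \eqref{vir}.
\end{proof}

\subsection{Choice of the gauge}

From now on $\om\in\cE'\cap\cE''$.

\begin{lemma}\label{gauge}
The objects in \eqref{form} can be chosen so that, for some cube $\cC=(c-1,c)^n$ and a constant $c_0=c_0(n,d)>0$,
\begin{equation}\label{margin}
\dist\big(p(\cV f_a),\R^n\setminus\cC\big)\ge c_0\br a^{-d-1}\qquad\text{for all }a\in\N^d .
\end{equation}
\end{lemma}

\begin{proof}
Start from any choice and put $p_a:=p(\cV f_a)$. By admissibility $|p_a|\le C\mu\br a$. Take $c_0$ with $2nc_0\sum_a\br a^{-d-1}<\frac12$. Then there is $c\in[\frac14,\frac34]$ such that, for all $a$, each component of $p_a$ is at distance at least $c_0\br a^{-d-1}$ from $c+\Z$. Define $k'_a\in\Z^n$ by $p_a+k'_a\in\cC$. A component of $k'_a$ vanishes if the corresponding component of $p_a$ has modulus less than $\frac14$. Hence $|k'_a|\le4|p_a|\le C\mu\br a$.

By Lemma \ref{adm}, $G'f_a:=e^{\im k'_a\cdot\theta}f_a$ is admissible. Replace $\cV$, $\lambda_a$, $R$ by $\cV G'$, $\lambda_a+\om\cdot k'_a$, $(G')^*RG'$. Then \eqref{form} still holds, and \eqref{margin} follows from \eqref{p}.
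\end{proof}

\subsection{Homological equation}

We run the scheme of Section \ref{sec3} in the basis $(f_a)$, with
$$A_0=\im H_*,\quad P_0=\im R,\quad\gamma_*=\eps^4,\quad\mu_*=\eps,\quad\tau=\tau_3+d,\qquad\text{where }\tau_3:=4r_0+2d+2 .$$
Lemma \ref{iter} applies because $R$ is negligible. Suppose that steps $0,\dots,m-1$ have been performed with skew-adjoint $X_j$ and $Y_j$. Write $A_m=\im H_m$ and $H_m=H_*+S_m$. Then
\begin{equation}\label{stepm}
|S_m|_s\le C_s\eps^5,\qquad|\Phi_m^{\pm1}-1|_s\le C_s\eps,\qquad|P_m|_0\le C\eps^5L_m^{-\tau_3}.
\end{equation}
So $\cV_m:=\cV\Phi_m$ is admissible, uniformly in $m$, and
\begin{equation}\label{Km}
\cV_m^*K\cV_m=\om\cdot D_\theta+H_m-\im P_m .
\end{equation}
Since $S_m=\Pi_{L_m}S_m$, the selfadjoint operator $H_m$ preserves $E_m:={\rm span}\{f_a:\br a\le L_m\}$, a space of dimension at most $L_m^d$.

\begin{lemma}\label{melnikov}
If $\eps$ is small enough, independently of $m$, then any two eigenvalues $\lambda,\lambda'$ of $H_m|_{E_m}$ satisfy
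$$|\om\cdot k+\lambda-\lambda'|\ge\eps^4L_m^{-\tau_3}\qquad\text{for }0<|k|\le L_m .$$
\end{lemma}

\begin{proof}
Let $v\in E_m$ be a unit eigenvector with eigenvalue $\lambda$. By \eqref{ell}, $C^{-1}\le\lambda\le CL_m$. We first show that $p(\cV_mv)$ lies well inside $\cC$.

For $j\in\N$ the operator $H_m^j-H_*^j$ is bounded on $L^2$, uniformly in $m$, by \eqref{stepm}. Hence $\|H_*^jv\|\le\lambda^j+C_j$ and $\lambda^j\|H_*^{-j}v\|=\|H_*^{-j}H_m^jv\|\le C_j$. This means that
\begin{equation}\label{loc}
\|v\|_{2j}\le C_j\lambda^j\qquad\text{for all }j\in\Z .
\end{equation}
The operators $S_m$, $R$ and $\Phi_m-1$ are smoothing. Using \eqref{loc} with negative $j$, we get
\begin{equation}\label{small}
\|S_mv\|+\|Rv\|\le C\eps^5\lambda^{-\tau_3},\qquad\|(\Phi_m-1)v\|_{(1)}\le C\eps\lambda^{-d-1}.
\end{equation}
Since $(H_*-\lambda)v=-S_mv$, there is $a\in\N^d$ with $|\lambda_a-\lambda|\le C\eps^5\lambda^{-\tau_3}$. By \eqref{ell}, $\br a$ is comparable to $\lambda$. By \eqref{form},
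$$(K-\lambda)\cV v=\cV(R-S_m)v,\qquad(K-\lambda)\cV f_a=\cV(\lambda_a-\lambda+R)f_a .$$
So Proposition \ref{virial} applies to $\cV v$ and $\cV f_a$, with $\eta=C\eps^5\lambda^{-\tau_3}$ and $M=C\lambda^{r_0}$. It gives $|p(\cV v)-p(\cV f_a)|\le C\eps^{3/2}\lambda^{-d-1}$. Together with \eqref{p} and \eqref{small}, this yields $|p(\cV_mv)-p(\cV f_a)|\le C\eps\br a^{-d-1}$. For $\eps$ small, \eqref{margin} then implies
\begin{equation}\label{inside}
\dist\big(p(\cV_mv),\R^n\setminus\cC\big)\ge\tfrac12c_0\br a^{-d-1}\ge c_1L_m^{-d-1},
\end{equation}
with $c_1>0$ independent of $m$ and $\eps$.

Now suppose that the lemma fails for some $k,\lambda,\lambda'$, and let $v,v'$ be corresponding unit eigenvectors. Put $u:=e^{\im k\cdot\theta}\cV_mv$ and $u':=\cV_mv'$. By \eqref{stepm} and \eqref{Km}, both $\|(K-\lambda')u\|$ and $\|(K-\lambda')u'\|$ are at most $2\eps^4L_m^{-\tau_3}$. Both $\|u\|_{(r_0)}$ and $\|u'\|_{(r_0)}$ are at most $CL_m^{r_0}$. Proposition \ref{virial} and \eqref{p} give
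$$|k+p(\cV_mv)-p(\cV_mv')|\le C\eps L_m^{-d-1}.$$
But $p(\cV_mv)\in\cC$ and $k\in\Z^n\setminus\{0\}$, so $k+p(\cV_mv)\notin\cC$. By \eqref{inside} applied to $v'$, the left side is at least $c_1L_m^{-d-1}$. This is a contradiction when $C\eps<c_1$.
\end{proof}

\subsection{Passage to the limit and proof of Theorem \ref{quantum}}

Let $Y_m$ be the average of $\Pi_{L_m}P_m$, and put $\hat X_m(0):=0$. For $0<|k|\le L_m$, equation \eqref{hom} reads
$$\im\big(\om\cdot k+[H_m,\cdot]\big)\hat X_m(k)=-\widehat{\Pi_{L_m}P_m}(k)$$
in the space of operators on $E_m$. The map $\om\cdot k+[H_m,\cdot]$ is selfadjoint for the Hilbert--Schmidt product, with eigenvalues $\om\cdot k+\lambda-\lambda'$. By Lemma \ref{melnikov} its inverse has norm at most $\eps^{-4}L_m^{\tau_3}$. The sum of the moduli of the entries of a matrix on $E_m$ lies between its Hilbert--Schmidt norm and $L_m^d$ times that norm. Hence $|X_m|_0\le\eps^{-4}L_m^{\tau}|P_m|_0$. Since $P_m(\theta)$ is skew-adjoint, so are $Y_m$ and, by uniqueness, $X_m(\theta)$.

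Thus step $m$ can be performed, and by induction so can all steps. Lemma \ref{iter} provides limits $\Phi_\infty$ and $S_\infty$, with $\Phi_\infty(\theta)$ unitary, $|\Phi_\infty^{\pm1}-1|_s\le C_s\eps$ and $|S_\infty|_s\le C_s\eps^5$ for all $s$. The family $U:=\cV\Phi_\infty$ is admissible and satisfies $U^*KU=\om\cdot D_\theta+H_*+S_\infty$. \qed

\appendix
\section{Two examples on the optimality of the exponents}\label{app}

We take $d=n=1$, $H_0=-\partial_x^2+x^2$ and $\eps>0$ small. The first example is the classical parametric resonance. The second is the forced oscillator of Graffi and Yajima, discussed in \cite[Appendix A]{BGMR1}.

\begin{proposition}
(a) Let $W={\rm Re}\big(e^{\im\theta}(x+\im\xi)^2\big)$. If $|\om-4|<4\eps$, then \eqref{sob} fails for $s=1$.

(b) Let $W=x\cos\theta$. If \eqref{schro} is reducible with properties (i) and (ii) of Theorem \ref{main} for some $\beta_2>0$, then $|\om-2|\ge c\,\eps^{1-\beta_2}$, where $c>0$ depends only on the constants in (i) and (ii).
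\end{proposition}

Part (a) excludes $\beta_1>1$, and part (b) excludes $\beta_1+\beta_2>1$.

\begin{proof}
(a) By (P3), the substitution $\psi=e^{-\im\om tH_0/4}\varphi$ leads to the time independent Hamiltonian with symbol $(1-\frac\om4+\eps)x^2+(1-\frac\om4-\eps)\xi^2$. It is hyperbolic for $|\om-4|<4\eps$. The expectations of $x$ and $-\im\partial_x$ follow its classical flow, so they grow exponentially for suitable data in $\cS$. Hence so does $\|\psi(t)\|_1=\|\varphi(t)\|_1$.

(b) Let $\mu=\eps^{\beta_2}$. By (ii) with $s=-1$ and the min-max principle, $H_\infty$ has exactly one eigenvalue below $2$, and its unit eigenvector $g$ satisfies $\|g\|_1\le C$. Since $\|(H_\infty-1)e_0\|\le C\mu$, we may choose the phase of $g$ so that $\|g-e_0\|\le C\mu$. By (i) and (ii), $\|U_\om(\theta)g-e_0\|\le C\mu$ and $\|U_\om(\theta)g\|_1\le C$. As $\br{e_0,xe_0}=0$, the function
$$y(t):=\br{U_\om(\om t)g,\,x\,U_\om(\om t)g}$$
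satisfies $|y|\le C\mu$. It has period $2\pi/\om$ and is the expectation of $x$ along a solution of \eqref{schro}, so $\ddot y+4y=-2\eps\cos\om t$. Multiplying by $\cos\om t$ and averaging over a period gives $\eps\le C\mu\,|\om^2-4|$.
\end{proof}

\end{document}
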